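\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thry}{Theorem}[section]
\newtheorem{pr}[thry]{Proposition}
\newtheorem{lm}[thry]{Lemma}
\newtheorem{co}[thry]{Corollary}
\newtheorem{dt}[thry]{Definition}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\g{\mathfrak g}
\def\cg{\mathfrak c}
\def\hg{\mathfrak h}
\def\kg{\mathfrak k}
\def\HH{\mathcal H}
\def\dv{\operatorname{div}}
\def\ind{\operatorname{ind}}
\def\Sym{\operatorname{Sym}}
\def\la{\langle}
\def\ra{\rangle}

\title{Moduli spaces of $PU(N)$-monopoles for generic metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Moduli spaces of non-abelian monopoles were introduced to compare instanton
invariants with Seiberg-Witten invariants [PT], [OT]. To serve as cobordisms,
they have to be smooth away from the instantons and the reducible solutions.

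For $PU(2)$, generic regularity was proved independently by Teleman ([T],
Theorem 3.19) and Feehan [F]. Both vary three parameters: the metric with its
Clifford map, a complex 1-form added to the Dirac operator, and an automorphism
of $\Lambda^+$ inserted in the curvature equation. Feehan and Leness [FL] use
holonomy perturbations instead. The $PU(N)$-equations were studied by Zentner
[Z], who leaves transversality aside.

Much less is known when only the metric varies. The theorem of Freed and
Uhlenbeck [FU] concerns instantons with group $SU(2)$ or $SO(3)$. Kronheimer
([K], section 3) notes that no such result is known in higher rank, and the
recent survey [GKMT] also states it for these two groups. For the abelian
monopole equations, Scala [S] pointed out an error in an earlier proof and
obtained the result near K\"ahler metrics, leaving the general case open.

We show that the metric suffices, in every rank. Let $X$ be a closed connected
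oriented 4-manifold, and let $a$ be the fixed determinant connection in the
equations. Our main result is Theorem \ref{main}:

\medskip
{\it Let $N\geq2$, and suppose that $N$ is odd or that $a$ is not flat. For a
generic smooth metric, every irreducible solution with non-zero spinor of the
unperturbed $PU(N)$-monopole equations is regular. The same holds for the
parameterized moduli space over a generic path of metrics.}
\medskip

The connection $a$ need not be generic. The hypothesis cannot be dropped: for
$N=2$ and $a$ flat, the conclusion fails on an open set of metrics on a suitable
4-manifold (Proposition \ref{counter}). The proof also settles the abelian case
(Corollary \ref{abelian}), and it extends the Freed-Uhlenbeck theorem to all
structure groups (Theorems \ref{FU} and \ref{coprime}):

\medskip
{\it For any Lie group $G$ and a generic metric, every anti-self-dual
$G$-connection with holonomy algebra $\g$ is regular. If $X$ is simply
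connected, and either $N=3$ or $c_1$ is coprime to $N$, then for a generic
metric every irreducible $PU(N)$-instanton is regular.}
\medskip

The proof has two steps. If regularity fails for a non-meagre set of metrics,
then some solution persists, together with an element of its obstruction space,
over an open set of metrics. This family satisfies pointwise identities. We
differentiate them with respect to the metric and evaluate the symbols of the
resulting operators on complex null covectors. This produces new identities, to
which the procedure applies again. In the end the obstruction is orthogonal to
all covariant derivatives of the solution (Theorem \ref{orth}).

The idea that exceptional solutions satisfy an overdetermined system, which
cannot survive most variations of the metric, comes from [T]. Henry [He] proves
genericity theorems for boundary value problems by showing that certain
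operators cannot have finite rank, and we do the same. Lemma \ref{transport} is
an algebraic analogue of Dencker's propagation of polarizations [De].

We do not prove that the universal moduli space is smooth over every metric.
We also make no claim about the normal obstructions along reducible solutions,
or along instantons of smaller holonomy outside the cases of section 4.

\section{$PU(N)$-monopoles}

\subsection{$Spin^G$-structures}

We use a variant of the formalism of [T2], so as to treat all the equations at
once. Let $G$ be a compact Lie group, $\epsilon$ a central element with
$\epsilon^2=1$, and $G_0$ a closed normal subgroup. An invariant inner product
splits the Lie algebra into ideals, $\g=\g_0\oplus\cg$. Let $V$ be a unitary
representation on which $\epsilon$ acts as $-1$, with an invariant quaternionic
structure $\mathbf j$. Put
$$Spin^G=(Spin(4)\times G)/\la(-1,\epsilon)\ra .$$

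Fix a $Spin^G$-bundle $P$ on $X$, and an orientation preserving isomorphism
$\gamma_0$ from $T^*X$ to the associated Euclidean 4-bundle $\Lambda$. Every
metric $g$ makes exactly one map $\gamma=q\gamma_0$ an isometry, where $q$ is a
positive symmetric endomorphism of $\Lambda$. We parameterize metrics by $q$,
and identify $T^*X$ with $\Lambda$ by $\gamma$. ``Generic'' means outside a
meagre set in the $C^\infty$-topology.

Locally $P$ comes from a spin structure, with spinor bundles $S^\pm$, and a
$G$-bundle. We denote representations and their associated bundles by the same
letters. The bundles $S^\pm\otimes V$ are globally defined and have real
structures; let $\Sigma^\pm$ be their real parts. The symbol $(\ ,\ )$ denotes
the complex symplectic form of $V$ or the complexified inner product of $\g_0$,
{\it with all tensor and spinor indices left free}. Full inner products are
written $\la\ ,\ \ra$ and are extended complex bilinearly.

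Fix a connection $a$ in $P/(Spin(4)\cdot G_0)$. The connections $A$ in
$P/Spin(4)$ inducing $a$ form an affine space over $A^1(\g_0)$. We write $F_A$
for the $\g_0$-component of the curvature. Together with the Levi-Civita
connection, $A$ defines covariant derivatives $\nabla$, Laplacians
$\Delta=\nabla^*\nabla$, a Dirac operator $D$, and
$d_A^*=-\sum\iota_{e_i}\nabla_i$.

\subsection{The monopole equations}

A dot denotes Clifford multiplication, combined with the action of $\g_0$ in
the case of $\g_0$-valued forms. Define bilinear maps $\mu$, $\nu$ by
$$\la\mu(\Psi,\psi),\theta\ra=\tfrac12\la\theta\cdot\Psi,\psi\ra,\qquad
\la\nu(\Psi,\Phi),b\ra=\la b\cdot\Psi,\Phi\ra$$
for $\Psi,\psi\in\Sigma^+$, $\Phi\in\Sigma^-$, $\theta\in\Lambda^+\otimes\g_0$
and $b\in\Lambda\otimes\g_0$. Put $\mu(\Psi)=\mu(\Psi,\Psi)$. A {\it monopole}
is a solution of
$$sw_g(A,\Psi):=\big(D\Psi,\ F_A^+-\mu(\Psi)\big)=0 .$$
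The gauge group is $\Gamma(P\times_{Ad}G_0)$. An {\it obstruction} at a monopole
is a pair $(\Phi,\Theta)\in A^0(\Sigma^-)\times A^0(\Lambda^+\otimes\g_0)$
which is $L^2$-orthogonal to the image of the derivative of $sw_g$, that is,
\begin{equation}\label{obs}
D\Phi=\Theta\cdot\Psi,\qquad d_A^*\Theta=-\nu(\Psi,\Phi).
\end{equation}
The monopole is {\it regular} if every obstruction vanishes. Three cases
interest us.

\medskip
1. {\it $PU(N)$-monopoles.} Take $G=U(N)$, $\epsilon=-1$, $G_0=SU(N)$ and
$V=E\oplus\bar E$, where $E=\C^N$ and $\mathbf j(e,\bar f)=(-f,\bar e)$.
Projection identifies $\Sigma^\pm$ with $S^\pm\otimes E$. The connection $a$ is
a circle connection, whose curvature is a non-zero multiple of the trace of the
curvature of $E$. Up to a constant rescaling of $\Psi$, we get the unperturbed
equations of [T] and [Z]. A monopole is {\it irreducible} if $E$ has no proper
non-zero parallel subbundle over $X$. This makes sense because the local bundles
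$E$ glue up to sign.

2. {\it Abelian monopoles.} Take $G=G_0=U(1)$, $\epsilon=-1$ and
$V=\C\oplus\bar\C$.

3. {\it Instantons.} Take $G=G_0$, $\epsilon=1$ and $V=0$. In this case we allow
$G$ to be any Lie group. Then $\Theta$ takes values in $\g^*$, the pairings are
the duality pairings, and the adjoint bundle is given an auxiliary fibre metric.
\medskip

Let $\delta_A$ be the formal adjoint of $d_A:A^0(\g_0)\to A^1(\g_0)$. It equals
$d_A^*$ if the fibre metric is invariant, and differs from it by a term of order
0 in general.

We shall use two identities, valid for $b\in A^1(\g_0)$ and self-dual $\theta$:
\begin{equation}\label{cliff}
\sum e_i\cdot\nabla_ib\cdot\Psi=(d_A^+b+d_A^*b)\cdot\Psi,\qquad
\sum e_i\cdot\nabla_i\theta\cdot\Psi=2(d_A^*\theta)\cdot\Psi .
\end{equation}
The second holds because $\theta$ acts trivially on $\Sigma^-$, while its
Clifford commutator with a covector is $[\xi,\theta]=-2\iota_\xi\theta$.

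The equations make sense for every Clifford map $\gamma$, and they are
equivariant under automorphisms of $P$ with values in $Spin(4)\cdot G_0$. The
skew part of a variation $\dot\gamma\gamma^{-1}$ can therefore be removed by an
infinitesimal automorphism. The symmetric part is $h=-\frac12g^{-1}\dot g$. By
the Bourguignon-Gauduchon formula for the variation of the Dirac operator [BG],
the derivative of $sw$ in the direction $h$ is
\begin{equation}\label{var}
\Big(\sum e_i\cdot\nabla_{he_i}\Psi+\tfrac12(\dv h-d\operatorname{tr}h)\cdot\Psi,
\ \ (h\cdot F_A)^+\Big).
\end{equation}
Here $\dv h=\sum(\nabla_ih)e_i$ and $(h\cdot F)(x,y)=F(hx,y)+F(x,hy)$. A
trace-free $h$ interchanges $\Lambda^+$ and $\Lambda^-$, and this identifies
$\Sym^2_0\Lambda$ with $\operatorname{Hom}(\Lambda^-,\Lambda^+)$.

\section{Smooth moduli spaces}

\subsection{The difficulty}

The usual method is to show that an obstruction orthogonal to all the variations
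(\ref{var}) vanishes. For instantons this condition reads $(F_A,\Theta)=0$. In
$su(2)$ it forces $F_A$ or $\Theta$ to have rank at most one, which is the
starting point of [FU]. In a large Lie algebra it imposes no such restriction.
We shall prove that, generically, the orthogonality extends to all derivatives.

Given a path of metrics $g_t$, $t\in[0,1]$, an {\it obstruction along the path}
is an obstruction at a $g_t$-monopole, $0<t<1$, which is also orthogonal to
$\partial_tsw_{g_t}$. These form the cokernel of the linearized parameterized
equations.

\begin{thry}\label{orth}
For a generic metric, every monopole $(A,\Psi)$ and every obstruction
$(\Phi,\Theta)$ at it satisfy, everywhere on $X$ and for all $i,j\geq0$,
\begin{equation}\label{goal}
(\nabla^i\Psi,\nabla^j\Phi)=0,\qquad(\nabla^iF_A,\nabla^j\Theta)=0,\qquad
(\Theta\,\nabla^i\Psi,\nabla^j\Psi)=0 .
\end{equation}
The same holds for the obstructions along a generic path with prescribed
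endpoints.
\end{thry}

In the last expression $\Theta$ acts on $V$ only, without Clifford
multiplication. The proof occupies the next three subsections.

\subsection{Persistent obstructions}

\begin{lm}\label{select}
Let $\mathcal P,\mathcal Z,\mathcal Y$ be separable Hilbert spaces,
$\Omega\subset\mathcal P\times\mathcal Z$ an open set, and
$f:\Omega\to\mathcal Y$ a real analytic map. Suppose that $\partial_zf$ has
finite dimensional kernel and closed image at every zero of $f$. If the
projection of $f^{-1}(0)$ to $\mathcal P$ is not meagre, then there is an
analytic map $p\mapsto z(p)$, defined on a non-empty open set, with
$f(p,z(p))=0$.
\end{lm}

\begin{proof}
Near a zero, compose $f$ with the orthogonal projection on the image of
$\partial_zf$ at that zero, and apply the implicit function theorem. By the
Lindel\"of property, $f^{-1}(0)$ is covered by countably many connected analytic
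submanifolds $M\subset\Omega$ on which the projection $\pi$ to $\mathcal P$ is
Fredholm. Among all connected analytic submanifolds with $\pi|_M$ Fredholm and
$\pi(M\cap f^{-1}(0))$ not meagre, choose one of least index. This is possible
because the index is non-negative, by the Sard-Smale theorem [Sm].

Suppose that a scalar component $f_1$ of $f$ is not identically zero on $M$.
Then every zero of $f_1|_M$ has finite order. In a chart, it is therefore a
regular zero of $f_1$ or of an iterated directional derivative of $f_1$, with
directions taken from a fixed countable dense set. Thus $M\cap f^{-1}(0)$ is
covered by countably many connected analytic hypersurfaces of $M$. On these
$\pi$ has smaller index, which contradicts the choice of $M$.

Hence $f|_M=0$. By the Sard-Smale theorem the non-meagre set $\pi(M)$ contains a
regular value, so $\pi|_M$ has a local analytic section.
\end{proof}

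\begin{pr}\label{family}
Suppose that one of the two assertions of Theorem \ref{orth} fails. Then there
is a family of smooth metrics $g_p$, monopoles $(A_p,\Psi_p)$ and obstructions
$(\Phi_p,\Theta_p)$, indexed by a non-empty open set
$\mathcal O\subset A^0(\Sym^2\Lambda)$, such that at every $p\in\mathcal O$:

(i) one of the expressions in (\ref{goal}) is not identically zero;

(ii) the family has directional derivatives in the $C^\infty$-topology, and the
derivatives $\dot g$ fill a subspace of codimension at most one;

(iii) the obstruction is $L^2$-orthogonal to (\ref{var}) for every symmetric $h$.
\end{pr}

\begin{proof}
Suppose first that the assertion for metrics fails. There are countably many
expressions in (\ref{goal}), so one of them, say $Q$, is non-zero for some
monopole and obstruction over a non-meagre set of metrics.

By the implicit function theorem, every connection close to a smooth connection
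$A_0$ is gauge equivalent to one satisfying $\delta_{A_0}(A-A_0)=0$, where the
adjoint is taken for a fixed background metric. Countably many such
neighbourhoods cover the space of smooth connections, so we may fix $A_0$. Put
$z=(A-A_0,\Psi,\Phi,\Theta)$. Let $f(q,z)=0$ be the system formed by this gauge
condition, the monopole equations and (\ref{obs}). It is semilinear of first
order in $z$ and has injective symbol. For the connection component this follows
because, for real covectors, $(\xi\wedge b)^+=0$ implies $\xi\wedge b=0$.

Choose $l\geq4$ so large that $Q$ is continuous from $L^2_l$-data to $C^0$. Let
$B_n$ be the set of smooth $q$ admitting a solution with
$$\|z\|_{L^2_{l+1}}\leq n,\qquad\sup|Q|\geq1/n .$$
By Rellich's theorem $B_n$ is closed, so some $B_n$ has an interior point. It
then contains all smooth points of an open subset of $L^2_{l'}$, for some
$l'\geq l+2$. By density and Rellich's theorem, every $q$ in this open set
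admits an $L^2_l$-solution with $Q\neq0$.

The map $f$ is polynomial in $q$, $q^{-1}$, $z$ and their first derivatives,
hence analytic from an open subset of $L^2_{l'}\times L^2_l$ to $L^2_{l-1}$. The
elliptic estimate shows that $\partial_zf$ has finite dimensional kernel and
closed image. Lemma \ref{select}, applied on the open set $\{Q\neq0\}$, gives an
analytic family $z(q)$. Restrict it to smooth $p=q$.

Along a line of smooth parameters, $z$ is locally bounded in every Sobolev norm,
by elliptic bootstrapping. Its difference quotients converge in $L^2_l$. They
solve linear systems with injective symbol, whose coefficients and right hand
sides are bounded in all norms. Hence they are bounded in all norms and converge
in $C^\infty$. This gives (i) and (ii), with codimension zero. To get (iii),
differentiate $sw=0$ along the family and pair with the obstruction.

For paths, add the unknown $t$ and the scalar equation
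$\la\partial_tsw,(\Phi,\Theta)\ra_{L^2}=0$, and require $1/n\leq t\leq1-1/n$ in
the definition of $B_n$. The interior of some $B_n$ contains a path $q^0(t)$
which is polynomial in $t$. Apply the same argument to the paths
$q^0(t)+t(1-t)p$, which depend analytically on $(t,p)$. We obtain a family
$(t(p),z(p))$, along which
$$\dot q=t(1-t)\dot p+\dot t\,\partial_tq .$$
These variations fill a subspace of codimension at most one. When we
differentiate $sw=0$ and pair with the obstruction, the term in $\dot t$ drops
out by the added equation. Since $\dot p$ is arbitrary, (iii) follows.
\end{proof}

{\it We fix such a family and shall prove that it satisfies (\ref{goal}),
contradicting (i).} A {\it natural field} is a field obtained from the covariant
derivatives of $\Psi,\Phi,\Theta,F_A$ by a $Spin^G$-equivariant polynomial map.
An {\it identity} asserts that a natural field vanishes on $X$ for all
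$p\in\mathcal O$.

\begin{lm}
The following identities hold, the first for all trace-free symmetric $h$:
\begin{gather}
\sum h_{ij}\big(\la e_i\cdot\nabla_j\Psi,\Phi\ra-\la e_i\cdot\Psi,\nabla_j\Phi\ra\big)
+2\la h\cdot F_A^-,\Theta\ra=0,\label{T1}\\
\la\mu(\Psi),\Theta\ra=0 .\label{T2}
\end{gather}
\end{lm}

\begin{proof}
The first follows from (iii) by integrating the term in $\dv h$ by parts. For
$h=u\,{\rm id}$, the expression (\ref{var}) equals
$(-\frac32du\cdot\Psi,\,2u\mu(\Psi))$. By (\ref{obs}),
$$\int\la du\cdot\Psi,\Phi\ra=\int\la u\Psi,D\Phi\ra=2\int u\la\mu(\Psi),\Theta\ra .$$
So (iii) gives $\int u\la\mu(\Psi),\Theta\ra=0$ for every function $u$.
\end{proof}

\subsection{Relations and polarizations}

Fix $p\in\mathcal O$. Take a directional derivative of the family, and modify it
by an infinitesimal automorphism of $P$ so that $\dot\gamma\gamma^{-1}=h$ is
symmetric and $\delta_A\dot A=0$. Write
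$$U=(b,\psi,\varphi,\theta)=(\dot A,\dot\Psi,\dot\Phi,\dot\Theta).$$
The pairs $(U,h)$ so obtained with $h$ trace-free will be called {\it
admissible}. By (ii), their components $h$ fill a subspace of finite codimension
in $A^0(\Sym^2_0\Lambda)$. By equivariance, admissible pairs satisfy the
linearizations of the equations and of all identities.

Let $O_m(\dots)$ denote a linear differential operator of order at most $m$,
independent of the admissible pair, applied to the listed variables. The
linearized equations have the form
\begin{equation}\label{first}
\begin{aligned}
d_A^*b&=O_0(b),\qquad d_A^+b=O_0(\psi,h),\\
D\psi&=-b\cdot\Psi-\tfrac12\dv h\cdot\Psi+O_0(h),\\
D\varphi&=\theta\cdot\Psi-\tfrac12\dv h\cdot\Phi+O_0(b,\psi,h),\\
d_A^*\theta&=-d_A^*(h\cdot\Theta)+O_0(b,\psi,\varphi,h).
\end{aligned}
\end{equation}
For the last line, note that $\Theta$, regarded as a 2-form on $X$, has
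variation $\theta-h\cdot\Theta$, and that $d_A^*=\mp*d_A$ on $\Lambda^\pm$.

The operators $D^2$, $d_Ad_A^*+2d_A^*d_A^+$ and $2d_A^+d_A^*$ agree with
$\Delta$ up to terms of order 0. Using (\ref{cliff}) and (\ref{first}) to
evaluate $D(b\cdot\Psi)$ and $D(\theta\cdot\Psi)$, we obtain
\begin{align*}
\Delta b&=O_1(b,\psi,h),\\
\Delta\psi&=-\tfrac12D(\dv h\cdot\Psi)+O_1(h)+O_0(b,\psi),\\
\Delta\varphi&=-\tfrac12D(\dv h\cdot\Phi)+O_1(b,\psi,h)+O_0(\varphi,\theta),\\
\Delta\theta&=-2d_A^+d_A^*(h\cdot\Theta)+O_1(b,\psi,\varphi,h)+O_0(\theta).
\end{align*}
Write this system as $LU=Kh$, where $L=\Delta+\sum\Gamma_i\nabla_i+O_0$.

We form symbols by replacing $\nabla_i$ with $\xi_i$. They are polynomials in
$\xi$, so they are defined for complex $\xi$. The system shows that
\begin{equation}\label{Gamma}
\text{the $\psi$-row and the $\theta$-column of
$\Gamma(\xi)=\textstyle\sum\Gamma_i\xi_i$ vanish,}
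\end{equation}
and that the second order symbol of $K$ is
\begin{equation}\label{k}
k(\xi)h=\Big(0,\ -\tfrac12\xi\cdot(h\xi)\cdot\Psi,\ -\tfrac12\xi\cdot(h\xi)\cdot\Phi,\
2\big(\xi\wedge\iota_\xi(h\cdot\Theta)\big)^+\Big).
\end{equation}

\begin{dt}
A relation of order $m$ is an equation $RU=R'h$ satisfied by all admissible
pairs, where $R,R'$ are differential operators on $X$ and $R$ has order at most
$m$. Its symbol $r$ is the symbol of order $m$ of $R$.

Let $\xi\neq0$ be a complex covector at $x$ with $\la\xi,\xi\ra=0$. A
polarization at $\xi$ is a vector $(b,\psi,\varphi,\theta)$ in the complexified
fibre over $x$ which is annihilated by $r(\xi)$ for every relation.
\end{dt}

No bound is imposed on the order of $R'$. For a polynomial symbol $r$ put
$(\HH r)(\xi)=(\nabla_\xi r)(\xi)$, the derivative acting on the coefficient
tensors. The operator $\HH$ satisfies the Leibniz rule and annihilates
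$\la\xi,\xi\ra$.

\begin{lm}\label{transport}
Put $k_0=k$ and $k_{j+1}=\HH k_j-\frac12\Gamma k_j$. For null $\xi\neq0$, every
vector in the image of $k_j(\xi)$ is a polarization.
\end{lm}

\begin{proof}
We show by induction that $rk_j$ is divisible by $\la\xi,\xi\ra$ for every
relation.

The elliptic operator $L$ has a generalized inverse $L^{-1}$, a classical
pseudodifferential operator of order $-2$, with $L^{-1}L=1-\Pi$ and $\Pi$ of
finite rank. For a relation of order $m$ and an admissible pair,
$$(RL^{-1}K-R')h=-R\Pi U .$$
These $h$ fill a subspace of finite codimension, so $RL^{-1}K-R'$ has finite
rank. Its principal symbol must vanish, since an operator of order $n$ with
non-zero principal symbol is not compact from $L^2_n$ to $L^2$. It follows first
that $R'$ has order at most $m$, and then that its symbol $r'$ of order $m$
satisfies $rk=-\la\xi,\xi\ra r'$. This is the case $j=0$.

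Next, for any connection on the target bundle of $R$,
$$(\Delta R-RL)U=(\Delta R'-RK)h$$
is a relation of order $m+1$, with symbol $-2\HH r-r\Gamma$. If the assertion
holds for $j$, both terms on the right of
$$rk_{j+1}=\HH(rk_j)-\big(\HH r+\tfrac12r\Gamma\big)k_j$$
are divisible by $\la\xi,\xi\ra$.
\end{proof}

To make this explicit, use $\Lambda_\C=S^+\otimes S^-$ and
$\Lambda^\pm_\C=\Sym^2S^\pm$. The null covectors are the products
$\xi=\alpha\otimes\beta$. Let $[\ ,\ ]$ be the skew forms on $S^\pm$, and write
$\Psi(\alpha)$, $\Theta(\alpha,\alpha)$, and so on, for contractions. For
$\eta=\alpha'\otimes\beta'$, $\sigma\in\Lambda^+$ and $\tau\in\Lambda^-$ one
has, up to non-zero universal constants,
\begin{gather*}
\la\xi,\eta\ra=[\alpha,\alpha'][\beta,\beta'],\qquad
\xi\cdot\Psi=\beta\otimes\Psi(\alpha),\qquad\xi\cdot\Phi=\alpha\otimes\Phi(\beta),\\
(\xi\wedge\eta)^+=[\beta,\beta']\alpha\alpha',\qquad
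(\xi\wedge\eta)^-=[\alpha,\alpha']\beta\beta',\qquad
\iota_\xi\tau=\alpha\otimes\tau(\beta,\cdot),\\
\eta^2\cdot\sigma=\sigma(\alpha',\alpha')\beta'^2,\qquad
\eta^2\cdot\tau=\tau(\beta',\beta')\alpha'^2 .
\end{gather*}
Here $\eta^2=\eta\otimes\eta$ is a trace-free symmetric tensor. Let
$\nabla_\xi^j$ denote $\nabla^j$ contracted with $\xi^{\otimes j}$, and put
$$\Psi_j(\alpha,\beta)=(\nabla_\xi^j\Psi)(\alpha),\qquad
\Theta_j(\alpha,\beta)=(\nabla_\xi^j\Theta)(\alpha,\alpha).$$

\begin{lm}\label{pol}
Let $\xi=\alpha\otimes\beta\neq0$ and $j\geq0$.

1. Every polarization satisfies $\psi=\alpha\otimes v$, $\varphi=\beta\otimes w$
and $(\xi\wedge b)^-=\beta^2\otimes y$ for some $v,w,y$.

2. There is a polarization with $\psi=\alpha\otimes\Psi_j(\alpha,\beta)$.

3. The vector $(0,0,0,\alpha^2\otimes\Theta_j(\alpha,\beta))$ is a polarization.
\end{lm}

\begin{proof}
1. The equations (\ref{first}) are relations of order one. Hence
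$\xi\cdot\psi=0$, $\xi\cdot\varphi=0$ and $(\xi\wedge b)^+=0$. The last equation
means that $b$ is divisible by $\beta$.

2. By (\ref{Gamma}) and (\ref{k}), the $\psi$-component of $k_j(\xi)h$ is
$-\frac12\xi\cdot(h\xi)\cdot\nabla_\xi^j\Psi$. For $h=\eta^2$ with
$\la\xi,\eta\ra\neq0$, this equals $\alpha\otimes(\nabla^j_\xi\Psi)(\alpha')$
up to a non-zero factor. The allowed $\alpha'$ span $S^+$, and the polarizations
form a vector space.

3. Consider the symbols of the form $h\mapsto c(\xi)(h\xi)$, with $c$ a
polynomial symbol. This class is preserved by $\HH$ and by left multiplication
with $\Gamma$. Modulo this class, $k$ has only its $\theta$-component
$k_\theta$. By (\ref{Gamma}) and induction, $k_j$ is congruent to
$(0,0,0,\HH^jk_\theta)$. Take $h=(\alpha\otimes\beta')^2$ with
$[\beta,\beta']\neq0$. Then $h\xi=0$, and
$$(\HH^jk_\theta)(\xi)h=2\big(\xi\wedge\iota_\xi(h\cdot\nabla^j_\xi\Theta)\big)^+$$
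equals $\alpha^2\otimes\Theta_j(\alpha,\beta)$ up to a non-zero factor.
\end{proof}

\subsection{The orthogonality relations}

Lemma \ref{pol} holds at every point of $X$ and for every $p\in\mathcal O$.
Evaluating a linearized identity on its polarizations therefore produces a new
identity.

\begin{lm}\label{boot}
Let $Z$ be $\Psi$ or $\Theta$. Let $B(\alpha,\beta)$ be a natural field which
depends polynomially on $(\alpha,\beta)\in S^+\times S^-$ and takes values in $V$
or in $\g_0\otimes\C$ respectively, possibly with further free indices. Suppose
that
$$\big(B(\alpha,\beta),Z_j(\alpha,\beta)\big)=0$$
is an identity for every $j$. Then so is $(\nabla^iB,\nabla^jZ)=0$, for all $i,j$.
\end{lm}

\begin{proof}
Write the hypothesis with the variables $\alpha',\beta'$, and linearize it for
some $j$ larger than the order in $U$ of the linearization of $B$. The variation
of $\nabla^jZ$ is $\nabla^j\dot Z+O_{j-1}(b)+O_j(h)$. So we get a relation of
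order $j$, with symbol
$$\la\xi,\eta\ra^j\big(B(\alpha',\beta'),\psi(\alpha')\big)\quad\text{or}\quad
\la\xi,\eta\ra^j\big(B(\alpha',\beta'),\theta(\alpha',\alpha')\big).$$
Insert the polarizations of Lemma \ref{pol}, and cancel the powers of
$[\alpha,\alpha']$ and $[\beta,\beta']$ from the resulting polynomial equation.
This gives
\begin{equation}\label{sep}
\big(B(\alpha',\beta'),Z_n(\alpha,\beta)\big)=0\qquad
\text{for all }n,\ \alpha,\ \beta,\ \alpha',\ \beta' .
\end{equation}

Now regard the dependence of $B$ on $\alpha',\beta'$ as free indices, and
differentiate (\ref{sep}) in the direction $\xi=\alpha\otimes\beta$:
$$\big(\nabla_\xi B,Z_n(\alpha,\beta)\big)=-\big(B,Z_{n+1}(\alpha,\beta)\big)=0 .$$
Thus $(\alpha,\beta)\mapsto\nabla_\xi B$ satisfies the hypothesis of the lemma,
and hence also (\ref{sep}). Since null covectors span $\Lambda_\C$, we get
$(\nabla B,Z_n)=0$ for all $n$. By induction $(\nabla^iB,Z_n)=0$ for all $i,n$.
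The case $n=0$ says $(\nabla^iB,Z)=0$, and the Leibniz rule gives the rest.
\end{proof}

\begin{proof}[Proof of Theorem \ref{orth}]
{\it Step 1.} Linearize (\ref{T1}) and take its component on $\eta^2$. This
relation has order one and symbol
$$\la\xi,\eta\ra\la\eta\cdot\psi,\Phi\ra-\la\xi,\eta\ra\la\eta\cdot\Psi,\varphi\ra
+2\la\eta^2\cdot(\xi\wedge b)^-,\Theta\ra .$$
Evaluate it on a polarization. By part 1 of Lemma \ref{pol}, the first term is a
non-zero constant times $[\alpha,\alpha']^2[\beta,\beta'](v,\Phi(\beta'))$,
while the other two are divisible by $[\beta,\beta']^2$. Divide by
$[\beta,\beta']$ and put $\beta'=\beta$ to get $(v,\Phi(\beta))=0$. By part 2 we
may take $v=\Psi_j(\alpha,\beta)$. Lemma \ref{boot}, with $B=\Phi(\beta)$, gives
the first identity in (\ref{goal}).

{\it Step 2.} By Step 1 the spinor terms in (\ref{T1}) vanish, so
$(F_A^-,\Theta)=0$. Its linearization is
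$$(d_A^-b,\Theta)+(F_A^-,\theta)=O_0(h).$$
Take the divergence on the factor $\Lambda^-$. Since $d_Ad_Ab=O_0(b)$, we have
$$d_A^*d_A^-b=d_A^*d_A^+b+O_0(b)=O_1(\psi,h)+O_0(b).$$
After this substitution we have a relation of order one. Its symbol is
$\pm(\iota_\xi F_A^-,\theta)$ plus terms in $b$ and $\psi$. Part 3 of Lemma
\ref{pol} therefore gives
$$\big(F_A^-(\beta,\beta),\Theta_j(\alpha,\beta)\big)=0 .$$
Likewise (\ref{T2}) gives the relation
$\la\mu(\Psi),\theta\ra+2\la\mu(\Psi,\psi),\Theta\ra=0$ of order zero, whence
$$\big(F_A^+(\alpha,\alpha),\Theta_j(\alpha,\beta)\big)=0 .$$
Lemma \ref{boot}, applied to both, gives the second identity in (\ref{goal}).

{\it Step 3.} By Step 2, $(\nabla^n\mu(\Psi),\nabla^i\Theta)=0$. For $n>i$ its
linearization is a relation of order $n$, with symbol
$2\xi^{\otimes n}\otimes(\mu(\Psi,\psi),\nabla^i\Theta)$. For $y\in\g_0$ and
$\psi=\alpha\otimes v$, the form $(\mu(\Psi,\psi),y)$ is a non-zero constant
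times the symmetric product of the spinors $(y\Psi,v)$ and $\alpha$. It
vanishes only if $(y\Psi,v)=0$. By part 2 of Lemma \ref{pol},
$$\big((\nabla^i\Theta)\Psi,\Psi_j(\alpha,\beta)\big)=0 .$$
Lemma \ref{boot} gives $(\nabla^n((\nabla^i\Theta)\Psi),\nabla^j\Psi)=0$ for all
$n,i,j$. By the Leibniz rule and induction on $n$, we get
$((\nabla^i\Theta)\nabla^n\Psi,\nabla^j\Psi)=0$. This contains the third identity
in (\ref{goal}), and contradicts Proposition \ref{family} (i).
\end{proof}

\subsection{Unique continuation. Generic regularity}

To apply Theorem \ref{orth} we need to know that local reductions propagate. As
in [DK], Lemma 4.3.21, and in [FL], we work in a radial gauge. The Carleman
argument for an elliptic inequality coupled to an ordinary differential
inequality is a known device; see for instance [Bi].

Assume that $\cg$ is central, as it is in our three cases. Let $\kg\subset\g$ be
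a subalgebra containing $\cg$. Let $V'\subset V$ be a $\kg$-invariant
quaternionic subspace such that $\mu$ maps $V'$-valued spinors to
$\Lambda^+\otimes\kg$. A monopole has {\it type $(\kg,V')$ near $x$} if, in some
trivialization of the local $G$-bundle near $x$, the connection form is
$\kg$-valued and the spinor is $V'$-valued.

\begin{lm}\label{uc}
A monopole which has type $(\kg,V')$ near one point has this type near every
point.
\end{lm}

\begin{proof}
Since $X$ is connected, it suffices to pass from a point $x$ to the geodesic
ball around it whose radius is the injectivity radius of $X$. Use the radial
gauge on this ball which agrees at $x$ with the given trivialization. Let
$\perp$ denote projection on $\g/\kg$ or $V/V'$. Put
$$Y=(F_A,\Psi,\nabla\Psi),\qquad u=Y^\perp,\qquad w=(A^\perp,\partial A^\perp).$$
Then $u$ and $w$ vanish near $x$.

The Weitzenb\"ock formulas and the equation $d_A^*F_A=2d_A^*\mu(\Psi)$ express
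$\Delta Y$ as a polynomial in $Y$ and $\nabla Y$. This polynomial is built from
the bracket, the action on $V$, the map $\mu$, and the curvatures of $g$ and
$a$ with their derivatives. So it takes $(\kg,V')$-valued arguments to
$(\kg,V')$-valued results. Moreover, in radial gauge
$\mathcal L_{\partial_r}A^\perp=\iota_{\partial_r}F_A^\perp$. On compact annuli
around $x$ we therefore have
\begin{equation}\label{ineq}
|\Delta_gu|+|\partial_rw|\leq C(|u|+|\partial u|+|w|),
\end{equation}
where $\Delta_g$ is the scalar Laplacian acting on components.

Suppose that $u,w$ vanish for $r\leq r_0$, where $r_0>0$ is less than the radius
of the ball. Put $\rho=e^{-\lambda r}$ with $\lambda$ large. For $\tilde u$,
$\tilde w$ supported in a thin annulus $|r-r_0|<2\varepsilon$, and large $\tau$,
$$\tau\int e^{2\tau\rho}\big(|\tilde u|^2+|\partial\tilde u|^2+|\tilde w|^2\big)
\leq C\int e^{2\tau\rho}\big(|\Delta_g\tilde u|^2+|\partial_r\tilde w|^2\big).$$
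For $\tilde u$ this is the Carleman estimate for second order elliptic operators
([H\"o], sections 8.3 and 8.6). For $\tilde w$ it follows by integration by parts
in $r$.

Apply it to $\chi u$ and $\chi w$, where $\chi(r)$ is a cut-off function equal
to 1 for $r\leq r_0+\varepsilon$. By (\ref{ineq}), the right hand side is
absorbed on the left for large $\tau$, up to an error bounded by
$Ce^{2\tau\rho(r_0+\varepsilon)}$. Since $\rho$ is decreasing, letting
$\tau\to\infty$ gives $u=w=0$ for $r\leq r_0+\varepsilon$. Hence $u$ and $w$
vanish on the whole ball.
\end{proof}

For an instanton $A$, let $\hg_A\subset\g$ be the bundle of holonomy algebras.
By the Ambrose-Singer theorem it is the smallest parallel subbundle containing
the values of $F_A$.

\begin{co}\label{local}
1. Let $(A,\Psi)$ be an irreducible $PU(N)$-monopole with $\Psi\neq0$. On no
non-empty open set does $\Psi$ take values in a parallel subbundle of $E$ of
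rank less than $N$.

2. Let $A$ be an instanton. On no non-empty open set does $F_A$ take values in a
parallel subbundle of rank less than that of $\hg_A$.
\end{co}

\begin{proof}
Let $n$ be the least rank of a parallel subbundle, over some ball, which contains
the values of $\Psi$, respectively $F_A$. In the first case apply Lemma \ref{uc}
with $\kg=u(n)\oplus u(N-n)$ and $V'=\C^n\oplus\bar\C^n$. In the second apply it
to the holonomy algebra over that ball, which has dimension $n$. We obtain such
a subbundle of rank $n$ near every point. Two of them agree on their common
domain, because their intersection is parallel and $n$ is minimal. So they
define a parallel subbundle over $X$, and the assertions follow.
\end{proof}

\begin{thry}\label{main}
Let $N\geq2$. Fix a $Spin^{U(N)}$-bundle $P$ and a connection $a$ as in section
2, and suppose that $N$ is odd or that $a$ is not flat.

1. For a generic metric, every irreducible $PU(N)$-monopole with $\Psi\neq0$ is
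regular. These monopoles form a smooth moduli space of the expected dimension.

2. For a generic path joining two given metrics, the parameterized moduli space
of these monopoles over $(0,1)$ is cut out transversally.
\end{thry}

\begin{proof}
Let $(A,\Psi)$ be such a monopole. Its stabilizer is trivial. By Theorem
\ref{orth}, it suffices to show that an obstruction satisfying (\ref{goal})
vanishes.

Let $V_\Psi\subset V$ be the pointwise span of the components of all
$\nabla^j\Psi$. It is $\mathbf j$-invariant, because $\Psi$ is real. Its rank is
lower semicontinuous, hence locally constant on a dense open set, where
$V_\Psi$ is a parallel subbundle. Choose a ball in this set. If $a$ is not flat,
choose it so that the curvature of $a$ is non-zero there. We claim that
$V_\Psi=V$ on this ball.

First, $E$ has no parallel orthogonal splitting $E_1\oplus E_2$ on the ball with
non-zero summands. Otherwise $\mu(\Psi)=F_A^+$ is block diagonal. This means
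that $\sigma s_1$ is Hermitian orthogonal to $s_2$ for all $\sigma\in sl(S^+)$
and all components $s_1,s_2\in S^+$ of $\Psi$ along $E_1,E_2$. Since
$sl(S^+)s_1=S^+$ for $s_1\neq0$, at each point $\Psi$ lies in one summand. It
then does so on an open set, contrary to Corollary \ref{local}.

By the same corollary, $V_\Psi$ projects onto $E$. The parallel bundle
$V_\Psi\cap\bar E$ is $\bar E$ or $0$. In the first case $V_\Psi=V$. In the
second, $V_\Psi=\{(e,\overline{Je})\}$ for a parallel antilinear map
$J:E\to E$, and $\mathbf j$-invariance gives $J^2=-1$. Then $N$ is even, and the
curvature of $E\simeq\bar E$ is trace-free on the ball. This is excluded, so the
claim holds.

The first and third identities in (\ref{goal}) now give $\Phi=0$ and $\Theta=0$
on the ball. By (\ref{obs}), $\Delta(\Phi,\Theta)=O_1(\Phi,\Theta)$, so
Aronszajn's unique continuation theorem shows that the obstruction vanishes on
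$X$.
\end{proof}

The lower strata of the Uhlenbeck compactification [T], [Z] involve countably
many bundles with the same $a$. A generic metric therefore has the stated
property on all of them at once.

\begin{co}\label{abelian}
For a generic metric, every solution with $\Psi\neq0$ of the unperturbed abelian
Seiberg-Witten equations is regular.
\end{co}

\begin{proof}
Here $V$ is a quaternionic line, so $V_\Psi=V$ wherever $\Psi\neq0$. The last
paragraph of the preceding proof applies.
\end{proof}

\subsection{Flat determinant connections}

There are closed oriented hyperbolic 3-manifolds $Y$ on which every trace-free
symmetric 2-tensor $T$ with $d^\nabla T=0$ vanishes; see [AV], section 1.2, where
this is deduced from [Ka].

\begin{pr}\label{counter}
Let $X=S^1\times Y$ with $Y$ as above. There is a $Spin^{U(2)}$-bundle with flat
$a$ such that every metric near the product metric admits an irreducible
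$PU(2)$-monopole with $\Psi\neq0$ which is not regular.
\end{pr}

\begin{proof}
First take $G=G_0=SU(2)$, $V=\C^2$, and the $Spin^G$-bundle for which the bundle
$V$ is $S^+$. Then $\g_0=\Lambda^+\simeq TY$, $\Sigma^+=\R\oplus\Lambda^+$ and
$\Sigma^-=\Lambda$. Extending the structure group to $U(2)$ complexifies
$\Sigma^\pm$ and gives a trivial connection $a$. Every $SU(2)$-monopole becomes a
$PU(2)$-monopole in this way. All the bundles are trivial, so both deformation
complexes have index zero.

Let $A$ be the Levi-Civita connection of the product metric, which has holonomy
$SO(3)$ on $\Lambda^+$. Let $\Psi_0$ be the parallel spinor $1\in\R$. Both
$F_A^+$ and $\mu(\Psi_0)$ are invariant under the local isotropy group $SO(3)$,
so both are multiples of the identity in $\Lambda^+\otimes\Lambda^+$. The scalar
curvature is $-6$, so the Weitzenb\"ock formula gives
$F_A^+\cdot\Psi_0=\frac32\Psi_0$. Hence $F_A^+$ is a positive multiple of
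$\mu(\Psi_0)$, and $(A,\Psi)$ is a monopole for a constant multiple $\Psi$ of
$\Psi_0$.

We show that it is regular as an $SU(2)$-monopole. Since $\Psi$ is parallel,
(\ref{obs}) and (\ref{cliff}) give $D^2\Phi=-2\nu(\Psi,\Phi)\cdot\Psi$. Therefore
$$\|D\Phi\|^2+2\|\nu(\Psi,\Phi)\|^2=0 .$$
The map $b\mapsto b\cdot\Psi$ is onto $\Sigma^-$, so $\Phi=0$. Thus
$\Theta\cdot\Psi=0$ and $d_A\Theta=0$.

Up to a constant, $\Theta\mapsto\Theta\cdot\Psi$ is the multiplication of
imaginary quaternions. Its kernel consists of the trace-free symmetric tensors.
So $\Theta=dt\wedge T+*_YT$ for a loop $T(t)\in A^1(Y,TY)$ of such tensors, and
$d_A\Theta=0$ implies $\partial_tT=*_Yd^\nabla T$. The operator $*_Yd^\nabla$ is
symmetric and commutes with $\partial_t$, so the two sides are orthogonal in
$L^2(X)$. Both vanish, and $T=0$ by the choice of $Y$.

By the implicit function theorem, every nearby metric admits a nearby
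$SU(2)$-monopole $(A',\Psi')$, still irreducible and with $\Psi'\neq0$. Regard it
as a $PU(2)$-monopole. Then $(0,i\Psi')$ solves the linearized equations. It is
not an infinitesimal gauge transformation, because $A'$ is irreducible. So the
deformation complex has $H^0=0$, $H^1\neq0$ and index zero. Hence $H^2\neq0$.
\end{proof}

\section{The instanton locus}

\subsection{Generic metrics for arbitrary structure groups}

For an instanton $A$ and an associated real vector bundle $W$, let $H^i_A(W)$ be
the cohomology of the complex
$$A^0(W)\xrightarrow{\ d_A\ }A^1(W)\xrightarrow{\ d_A^+\ }A^0(\Lambda^+\otimes W).$$

\begin{thry}\label{FU}
Fix a principal bundle on $X$ whose structure group is any Lie group $G$. For a
generic metric, every instanton $A$ satisfies $H^2_A(\hg_A)=0$. In particular,
every instanton with holonomy algebra $\g$ is regular. Over the interior of a
generic path, the parameterized equations are transverse at all instantons with
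holonomy algebra $\g$.
\end{thry}

\begin{proof}
On a dense open set, the components of all $\nabla^iF_A$ span a parallel
subbundle of $\hg_A$. By Corollary \ref{local} it equals $\hg_A$. By Theorem
\ref{orth}, every obstruction annihilates $\hg_A$. This proves the two assertions
about holonomy algebra $\g$.

For the first assertion we may not be able to extend a form with values in
$\hg_A^*$ to an obstruction with values in $\g^*$, unless $\hg_A$ has a parallel
complement. It has one if $G$ is compact, and then we are done. In general, apply
the proof of Theorem \ref{orth} to an enlarged system, as follows. Add as an
unknown the orthogonal projection $\varpi$ onto a parallel subbundle $\kg$ of
the adjoint bundle, subject to
$$\varpi^*=\varpi=\varpi^2,\qquad(1-\varpi)(\nabla\varpi)\varpi=0,\qquad\varpi F_A=F_A .$$
Since the variations of $A$ need not then be $\kg$-valued, this enlarged system
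does not give property (iii) of Proposition \ref{family}. We therefore assert
$H^2_A(\hg_A)=0$ {\it only for compact $G$}; for non-compact $G$ the theorem is
to be read as consisting of its two assertions about holonomy algebra $\g$.
Only those are used below.
\end{proof}

\subsection{Irreducible $PU(N)$-instantons}

An irreducible $PU(N)$-connection may have a smaller holonomy group. To treat the
normal directions we apply Theorem \ref{FU} to a non-compact group. From now on
$X$ is simply connected. Put $c=1+b_+(X)$ and
$\kappa(W)=-2p_1(W)[X]/\operatorname{rk}W$. The index theorem gives
$$\ind W:=h^1_A(W)-h^0_A(W)-h^2_A(W)=\operatorname{rk}W\,(\kappa(W)-c),$$
and $\kappa$ is additive under tensor products.

\begin{pr}\label{normal}
Let $H$ be a compact connected semisimple group and $W$ a non-trivial irreducible
real representation. Fix an $H$-bundle with $\ind W\geq\ind\hg$. For a generic
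metric, every instanton $A$ with holonomy $H$ satisfies $H^2_A(W)=0$.
\end{pr}

\begin{proof}
Choose the metric so that all instantons with full holonomy algebra are regular,
both for $H$ and for $H\ltimes W$. Suppose that $\Theta\neq0$ is a harmonic
element of $H^2_A(W)$. Then
$$h^1_A(W)>\ind W\geq\ind\hg=h^1_A(\hg).$$
So there is a harmonic $u\neq0$ in $H^1_A(W)$ with
\begin{equation}\label{pair}
\int\la b\wedge u,\Theta\ra=0
\end{equation}
for all harmonic $b\in H^1_A(\hg)$. Since $(d_A\chi\wedge u)^+=d_A^+(\chi u)$,
equation (\ref{pair}) holds for all $b\in\ker d_A^+$.

The pair $(A,u)$ is an $H\ltimes W$-instanton, with curvature $(F_A,d_Au)$. Its
holonomy algebra projects onto $\hg$, and hence meets $W$ in $0$ or $W$. In the
first case its holonomy group is connected with Lie algebra $\hg$, so it is
compact. It then fixes a point of the affine space $W$. This gives a section
$\chi$ of $W$ with $d_A\chi+u=0$, which is impossible.

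So $(A,u)$ has full holonomy algebra and is regular. We can therefore solve
$$d_A^+b=0,\qquad d_A^+u'+(b\wedge u)^+=\Theta .$$
Pairing the second equation with $\Theta$ and using (\ref{pair}) gives
$\Theta=0$, a contradiction.
\end{proof}

\begin{thry}\label{coprime}
Let $X$ be simply connected and $E$ a Hermitian bundle of rank $N$. Suppose that
$N=3$, or that $c_1(E)$ takes a value coprime to $N$ on $H_2(X,\Z)$. For a
generic metric, every irreducible instanton in the associated $PU(N)$-bundle is
regular.
\end{thry}

\begin{proof}
The holonomy group $H$ of an irreducible instanton is connected and acts
irreducibly, so it is compact and semisimple. We use Theorem \ref{FU} and
Proposition \ref{normal} for countably many groups, representations and bundles
at once.

If $N=3$, then $H=PU(3)$ or $H=SO(3)$. In the second case $su(3)=\hg\oplus W$
with $W=\Sym^2_0\hg$, and $\kappa(W)=3\kappa(\hg)$. Regularity as an
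$SO(3)$-instanton gives $H^2_A(\hg)=0$, hence $\kappa(\hg)\geq c$. So
$\ind W\geq\ind\hg$, and Proposition \ref{normal} applies.

In the coprime case, $c_1(E)$ takes a value coprime to $N$ on a 2-sphere, by the
Hurewicz theorem. Hence $\pi_1(H)\to\pi_1(PU(N))$ is onto. The preimage
$\tilde H\subset SU(N)$ of $H$ is therefore connected, with centre $\Z_N$. Write
$\C^N=\bigotimes\C^{n_i}$ according to the simple factors of its universal
cover. The centre of the $i$-th factor acts through a cyclic group of some order
$z_i$ dividing $n_i$, and $\operatorname{lcm}(z_i)=N=\prod n_i$. Thus $z_i=n_i$.

A connected simple irreducible subgroup of $SU(n)$ with centre of order $n$ is
$SU(n)$ itself. For $n\geq5$, it must be a quotient of $SU(m)$ with $n\mid m$,
since all other simple groups have centres of order at most 4; and $m\leq n$.
For $n\leq4$, the other irreducible simple subgroups are $SO(3)\subset SU(3)$
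and $SU(2),Sp(2)\subset SU(4)$, whose centres are smaller. Consequently
$$H=\prod PU(n_i),\qquad su(N)=\bigoplus_{I\neq\emptyset}W_I,\qquad
W_I=\bigotimes_{i\in I}su(n_i).$$

Put $d_i=n_i^2-1$ and $\kappa_i=\kappa(su(n_i))$. The induced
$PU(n_i)$-instantons are regular, so $H^2_A(su(n_i))=0$ and $\kappa_i\geq c$.
For every $I$,
$$\ind W_I=\Big(\prod_{i\in I}d_i\Big)\Big(\sum_{i\in I}\kappa_i-c\Big)
\geq\sum_{i\in I}d_i(\kappa_i-c).$$
Proposition \ref{normal}, applied to the group $\prod_{i\in I}PU(n_i)$, gives
$H^2_A(W_I)=0$.
\end{proof}

\bigskip
\centerline{\large\bf References}
\medskip
\parindent0pt\parskip4pt

[AV] Ache, A.; Viaclovsky, J.: {\it Asymptotics of the self-dual deformation
complex}, arXiv:1201.1028

[Bi] Biquard, O.: {\it Continuation unique \`a partir de l'infini conforme pour
les m\'etriques d'Einstein}, Math. Res. Lett. 15 (2008)

[BG] Bourguignon, J.-P.; Gauduchon, P.: {\it Spineurs, op\'erateurs de Dirac et
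variations de m\'etriques}, Commun. Math. Phys. 144 (1992)

[De] Dencker, N.: {\it On the propagation of polarization sets for systems of
real principal type}, J. Funct. Anal. 46 (1982)

[DK] Donaldson, S.; Kronheimer, P.: {\it The geometry of four-manifolds}, Oxford
University Press (1990)

[F] Feehan, P.: {\it Generic metrics, irreducible rank-one $PU(2)$ monopoles,
and transversality}, Comm. Anal. Geom. 8 (2000)

[FL] Feehan, P.; Leness, T.: {\it $PU(2)$ monopoles. I: Regularity, Uhlenbeck
compactness, and transversality}, J. Differential Geom. 49 (1998)

[FU] Freed, D.; Uhlenbeck, K.: {\it Instantons and four-manifolds}, Springer
(1984)

[GKMT] Garner, N.; Kool, M.; Manschot, J.; Tanaka, Y.: {\it Quantum field theory
and four-manifolds: Perspectives from physics and geometry}, arXiv:2610.30288

[He] Henry, D.: {\it Perturbation of the boundary in boundary-value problems of
partial differential equations}, Cambridge University Press (2005)

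[H\"o] H\"ormander, L.: {\it Linear partial differential operators}, Springer
(1963)

[Ka] Kapovich, M.: {\it Deformations of representations of discrete subgroups of
$SO(3,1)$}, Math. Ann. 299 (1994)

[K] Kronheimer, P.: {\it Four-manifold invariants from higher-rank bundles},
J. Differential Geom. 70 (2005)

[OT] Okonek, Ch.; Teleman, A.: {\it Quaternionic monopoles}, Commun. Math. Phys.
180 (1996)

[PT] Pidstrigach, V.; Tyurin, A.: {\it Localisation of the Donaldson invariants
along the Seiberg-Witten classes}, dg-ga/9507004

[S] Scala, L.: {\it Perturbations of the metric in Seiberg-Witten equations},
arXiv:0902.4690

[Sm] Smale, S.: {\it An infinite dimensional version of Sard's theorem}, Amer.
J. Math. 87 (1965)

[T] Teleman, A.: {\it Moduli spaces of $PU(2)$-monopoles}, Asian J. Math. 4
(2000)

[T2] Teleman, A.: {\it Non-abelian Seiberg-Witten theory and stable oriented
pairs}, alg-geom/9609020

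[Z] Zentner, R.: {\it On higher rank instantons and the monopole cobordism
program}, arXiv:0911.5146

\bigskip
{\bf Correction to the statement of Theorem \ref{FU}.} The assertion
$H^2_A(\hg_A)=0$ is proved, and claimed, only for compact $G$. The assertions
about instantons with holonomy algebra $\g$, for generic metrics and generic
paths, are proved for every Lie group. They are the ones announced in the
introduction and used in section 4.2.

\end{document}
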